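\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\mm}{\mathbf m}
\newcommand{\kk}{\mathbf k}
\newcommand{\jj}{\mathbf j}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
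\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}

\title{On Class Groups of Galois Extensions at Primes Dividing the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an arbitrary finite group and $p$ a prime, which may divide $|\Gamma|$. We study the $p$-part of the class group of a random $\Gamma$-extension $K$ of $\F_q(t)$, where $q$ is large and fixed and the fields are ordered by their product of ramified primes. For every finite $\Z_p[\Gamma]$-module $H$, we prove that a lower bound for $\#\Hom_\Gamma(\Cl(K),H)$ read off from the ramification of $K$ is nearly attained by 100\% of the fields. This determines the normal order of the $p$-rank of $\Cl(K)$, and shows that its fluctuation is a maximum of Gaussian variables. When $\Z_p[\Gamma]$ acts on a lattice through a full matrix ring and the reduction of the lattice is nontrivial, we compute the size of the corresponding genus part exactly for 100\% of the fields. We also prove that the remaining part has the Cohen--Lenstra moments. These last two results assume $p\nmid q-1$. The main tool is a count of Galois extensions with local conditions imposed on almost the whole conductor.
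\end{abstract}

\maketitle

\section{Introduction}

The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} describe the $p$-part of the class group of a random $\Gamma$-extension when $p\nmid|\Gamma|$. When $p$ divides $|\Gamma|$, the ramified primes force the class group to be large. For quadratic fields the forced part is given by Gauss's genus theory, and Gerth \cite{Gerth} predicted that what is left obeys the Cohen--Lenstra law. This suggests two questions for every $\Gamma$. How large is the part of the class group that ramification forces? How is the rest distributed?

To our knowledge, general answers have been proposed only for abelian $\Gamma$. In this paper we treat arbitrary finite groups, over $\F_q(t)$ with $q$ fixed.

\subsection{Main results}

Fix a nontrivial finite group $\Gamma$, a prime $p$, and a prime power $q$ coprime to $p|\Gamma|$. Put $Q=\F_q(t)$. By a \emph{$\Gamma$-extension} we mean a continuous surjection $G_Q\to\Gamma$ that is trivial on the decomposition group at $\infty$, and we denote it by the field $K$ that it cuts out. Let $\Cl(K)$ be the class group of the integral closure of $\F_q[t]$ in $K$. Let $\cA(n)$ be the set of $\Gamma$-extensions whose ramified places have total degree at most $n$.

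A \emph{color} of $\Gamma$ is a minimal nonempty subset of $\Gamma\setminus\{1\}$ stable under conjugation and $q$th powers. Every ramified place has a color, that of its inertia generator. We call $K\in\cA(n)$ \emph{balanced} if the places of each color have total degree at least $n/\log n$. For large $q$ the proportion of balanced fields tends to $1$ (Lemma~\ref{lem:places}). We write $\EE_n$ and $\PP_n$ for the average and the probability over the balanced fields in $\cA(n)$.

A pair $(\gamma,\delta)\in\Gamma^2$ is \emph{admissible} if $\gamma\neq1$ and $\delta\gamma\delta^{-1}=\gamma^{q^j}$ for some $j$. An inertia generator and a Frobenius element at a ramified place $v$ form such a pair $(\gamma_v,\delta_v)$. For a finite $\Z_p[\Gamma]$-module $H$, define
\[
w_{\gamma,\delta}(H)=\#H^1(\langle\gamma\rangle,H)^{\delta},\qquad
w_K(H)=\prod_{v\text{ ramified}}w_{\gamma_v,\delta_v}(H),\qquad
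g_K(H)=\max_{H'\subseteq H}w_K(H'),
\]
where the maximum is over submodules.

\begin{theorem}\label{thm:A}
Let $H$ be a finite $\Z_p[\Gamma]$-module, and assume that $q$ is sufficiently large in terms of $\Gamma$ and $H$. There are positive constants $c_1,c_2$, independent of $n$ and $K$, such that the following hold.
\begin{enumerate}
\item Every $\Gamma$-extension $K$ satisfies $\#\Hom_\Gamma(\Cl(K),H)\ge c_1\,g_K(H)$.
\item As $n\to\infty$,
\[
\PP_n\big(\#\Hom_\Gamma(\Cl(K),H)\le(\log n)^{c_2}g_K(H)\big)\longrightarrow1 .
\]
\item If the trivial module is not a composition factor of $H$, then
\[
\EE_n\big[\#\Hom_\Gamma(\Cl(K),H)/g_K(H)\big]=O(1).
\]
\end{enumerate}
\end{theorem}

The typical size of $g_K(H)$ is a power of $n$, so Theorem~\ref{thm:A} is precise enough to give the limit law of the $p$-rank. Let $o(\gamma)$ be the order of $q$ modulo $|\gamma|$. Let $\mathsf N_{\gamma,\delta}$ be independent standard Gaussian variables indexed by the admissible pairs. For a left ideal $H$ of $\F_p[\Gamma]$, put
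\[
\kappa(H)=\sum_{(\gamma,\delta)}\frac{\log_p w_{\gamma,\delta}(H)}{|\Gamma|\,o(\gamma)},\qquad
\mathsf X(H)=\sum_{(\gamma,\delta)}\frac{\log_p w_{\gamma,\delta}(H)}{\sqrt{|\Gamma|\,o(\gamma)}}\,\mathsf N_{\gamma,\delta},\qquad
\kappa=\max_H\kappa(H).
\]

\begin{theorem}\label{thm:B}
Assume that $q$ is sufficiently large in terms of $\Gamma$ and $p$. If $K$ is uniformly distributed in $\cA(n)$ and $n\to\infty$, then
\[
\frac{\rk_p\Cl(K)-\kappa\log n}{\sqrt{\log n}}\ \longrightarrow\ \max_{H:\ \kappa(H)=\kappa}\mathsf X(H)\qquad\text{in distribution.}
\]
\end{theorem}

The rational number $\kappa$ is positive exactly when $p$ divides $|\Gamma|$. Both theorems allow $p=2$ and $p\mid q-1$.

We turn to the second question. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$. Let $T$ be an $\cO[\Gamma]$-module that is free of rank $d$ over $\cO$, and put $T^*=\Hom_\cO(T,\cO)$. We assume that
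\begin{equation}\label{eq:hyp}
\Z_p[\Gamma]\to\End_\cO(T)\text{ is surjective, and $\Gamma$ acts nontrivially on }T/\pi T .
\end{equation}
Write $A_K=\Cl(K)[p^\infty]$. The Galois group over $Q$ of the Hilbert $p$-class field of $K$ defines a class $\xi_K\in H^2(\Gamma,A_K)$. We set
\[
\Cl_T(K)=\coker\Big(H_2(\Gamma,T^*)\xrightarrow{\ \xi_K\cap\ }(A_K\otimes_{\Z_p}T^*)_\Gamma\Big).
\]
This is the $T$-part of the class group, modulo a subgroup of bounded order.

For an admissible pair, let $\Delta_{\gamma,\delta}=\langle\gamma\rangle\rtimes\Z$, where $1\in\Z$ acts as conjugation by $\delta$. It maps to $\Gamma$ by $1\mapsto\delta$. Let $\Theta_{\gamma,\delta}$ be the torsion submodule of $H_1(\Delta_{\gamma,\delta},T^*)$, and let $\Theta$ be the direct sum of these modules. Let $\fa\subseteq\cO$ be the annihilator of $\Theta$, and let $\iota$ be the order of the image of $\Theta$ in $H_1(\Gamma,T^*)$. These objects depend on $q$ only through $q\bmod|\Gamma|$.

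\begin{theorem}\label{thm:C}
Assume \eqref{eq:hyp} and $p\nmid q-1$. Let $M$ be a finite $\cO$-module.
\begin{enumerate}
\item If $q$ is sufficiently large in terms of $\Gamma$ and $T$, then with $\PP_n$-probability tending to $1$,
\[
|\Cl_T(K)/\fa\Cl_T(K)|=\frac{1}{\iota\,|\cO/\fa|^{d}}\prod_{v\text{ ramified}}|\Theta_{\gamma_v,\delta_v}| .
\]
\item If $q$ is sufficiently large in terms of $\Gamma$, $T$ and $M$, then
\[
\lim_{n\to\infty}\EE_n\big[\#\Sur_\cO(\fa\Cl_T(K),M)\big]=|M|^{-d}.
\]
\item As $q\to\infty$, both the $\liminf$ and the $\limsup$ over $n$ of $\PP_n(\fa\Cl_T(K)\simeq M)$ tend to
\[
\frac{1}{|M|^d\,|\Aut_\cO M|}\prod_{i>d}\big(1-|\cO/\pi|^{-i}\big).
\]
\end{enumerate}
\end{theorem}

For example, \eqref{eq:hyp} holds for the standard lattice of rank $k-1$ of the symmetric group $S_k$ whenever $k\ge3$ and $p\nmid k$.

We do not prove the upper bounds or the limit laws over number fields. Since the threshold for $q$ depends on the module, we obtain the full distribution in Theorem~\ref{thm:C} only in the iterated limit (3). We expect that the factor $(\log n)^{c_2}$ in Theorem~\ref{thm:A} can be replaced by any function tending to infinity, but we prove this only in case (3).

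\subsection{Comparison to previous work}

\subsubsection{Good primes}
For $p\nmid|\Gamma|$, the Cohen--Lenstra--Martinet moments over $\F_q(t)$ were obtained in the limit $q\to\infty$ by Liu, Wood and Zureick-Brown \cite{LWZB}. Landesman and Levy \cite{LL1} obtained them for large fixed $q$, following the approach of Ellenberg, Venkatesh and Westerland \cite{EVW}. In that case $\fa=\cO$, and Theorem~\ref{thm:C} gives the same moments.

Cohen and Martinet call $p$ good for a central idempotent $e$ of the group algebra if $e$ is $p$-integral and $e\Z_p[\Gamma]$ is a maximal order. Hypothesis \eqref{eq:hyp} keeps a form of the second condition and drops the first.

\subsubsection{Bad primes}
Gerth's conjectures for cyclic fields of prime degree were proved by Smith \cite{Smith}; see also \cite{KP}. For abelian $\Gamma$, Liu \cite{Liu} defined an ideal $I_e$, which coincides with our $\fa$. She bounded the quotient of the class group by $I_e$ from below, and conjectured a Cohen--Lenstra law for the complementary submodule. She proved a weighted form of its moments, with $q\to\infty$ before $n\to\infty$. Koymans and Liu \cite{KL} determined the quotient for 100\% of the abelian $p$-extensions of $\Q$, with $p$ odd. Wang \cite{Wang} studied the unboundedness of the $p$-rank in other families. Our results apply to nonabelian groups, and our moments carry no weight.

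Koymans and Smith \cite{KS} conjecture that the lower bound for a Selmer group supplied by the Greenberg--Wiles formula is usually close to sharp, and they prove results in this direction when the Galois module is constant in the family. The quantity $g_K(H)$ is a bound of this kind. Theorem~\ref{thm:A} confirms their principle in a family where the Galois module varies with $K$.

\subsubsection{Sums over conductors}
Ellenberg and Shusterman \cite{ES} average several arithmetic functions over conductors of Galois extensions of $\F_q(t)$, among them the M\"obius function and the divisor functions. Shusterman \cite{Sh} had earlier treated the limit $q\to\infty$ by a monodromy computation. It is noted in \cite{ES} that the available counts do not cover conductors divisible by a growing modulus. Proposition~\ref{prop:linear} gives such a count on average over the modulus.

\subsection{Methods and outline of the paper}

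A surjection $\Cl(K)\to H$ corresponds to a point on the Hurwitz space of an extension $G$ of $\Gamma$ by $H$. The total number of these points is dominated by rare fields with many ramified places. To see a typical field, we count each point with the weight $1/w_K(H)$. This weight is a product of fractions, one for each ramified place, and it depends on the Frobenius elements at those places.

Section~\ref{sec:genus} contains the algebraic preliminaries. Section~\ref{sec:hurwitz} recalls what we need about Hurwitz spaces and proves a transitivity lemma. The deepest inputs are two theorems from the preprints \cite{LL1,LL2} of Landesman and Levy, stated as Theorem~\ref{thm:LL}.

In Section~\ref{sec:count} we count $G$-extensions with prescribed behavior on a large part of the conductor. As in Linnik's dispersion method, we estimate the variance of this count. It is a combination of point counts on Hurwitz spaces for a single rack, however many conditions are imposed. An elementary identity then converts this estimate into a count with multiplicative weights.

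Theorems~\ref{thm:A} and \ref{thm:B} are proved in Section~\ref{sec:AB}. Theorem~\ref{thm:C} is proved in Section~\ref{sec:C}, where we use an identity from \cite{Liu} to separate the genus part. Section~\ref{sec:conj} states the corresponding conjecture over $\Q$.

\subsection{Notation}

The order of a group element $g$ is $|g|$. We write $Z^1$ for a group of $1$-cocycles. Limits are taken as $n\to\infty$, and
\[
L=(\log n)^2 .
\]
Implied constants may depend on $q$ and on the groups, modules and weights under discussion. They never depend on $n$ or on a multidegree. An estimate containing $n^{-A}$ holds for every fixed $A$.

\section{Lifts and the genus bound}\label{sec:genus}

Let $H$ be a finite $\Z_p[\Gamma]$-module. For $\xi\in H^2(\Gamma,H)$, fix an extension
\[
1\to H\to G_\xi\to\Gamma\to1
\]
with class $\xi$. Let $c_\xi$ be the set of nontrivial elements of $G_\xi$ that have the same order as their image in $\Gamma$.

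A \emph{lift of an admissible pair} $(\gamma,\delta)$ is a lift of $\Delta_{\gamma,\delta}\to\Gamma$ to $G_\xi$. If $\delta\gamma\delta^{-1}=\gamma^{q^j}$, this is a pair $(g,y)$ above $(\gamma,\delta)$ with $g\in c_\xi$ and $ygy^{-1}=g^{q^j}$. A \emph{lift of $K$} is a lift $\rho:G_Q\to G_\xi$ of $G_Q\to\Gamma$ that is trivial at $\infty$ and whose inertia groups meet $H$ trivially.

\begin{lemma}\label{lem:lifts}
\begin{enumerate}
\item With $\Delta=\Delta_{\gamma,\delta}$, we have
\[
w_{\gamma,\delta}(H)=\frac{\#H^1(\Delta,H)}{\#H^0(\Delta,H)}=\frac{\#Z^1(\Delta,H)}{|H|}.
\]
The pair has $|H|\,w_{\gamma,\delta}(H)$ lifts if $\xi$ vanishes in $H^2(\Delta,H)$, and none otherwise.
\item Restriction to $G_K$ maps the lifts of $K$ to $G_\xi$ onto the set of $\phi\in\Hom_\Gamma(A_K,H)$ with $\phi_*\xi_K=\xi$. Each fiber has $\#Z^1(\Gamma,H)$ elements. A lift is surjective if and only if $\phi$ is.
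\end{enumerate}
\end{lemma}

\begin{proof}
There is an exact sequence
\[
0\to H^1(\Z,H^{\langle\gamma\rangle})\to H^1(\Delta,H)\to H^1(\langle\gamma\rangle,H)^\delta\to0,
\]
and its first group has the same order as $H^0(\Delta,H)$. The lifts of a homomorphism, if any exist, form a torsor under the $1$-cocycles. This proves (1).

By class field theory, the lifts of $K$ are the morphisms from the extension with class $\xi_K$ to $G_\xi$ that induce the identity on $\Gamma$. A map $\phi$ on the kernels extends to such a morphism exactly when $\phi_*\xi_K=\xi$. Its extensions form a torsor under $Z^1(\Gamma,H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Let $H'\subseteq H$. Consider the Selmer group in $H^1(G_Q,H')$ of the classes that vanish at $\infty$ and become unramified over $K$ at all finite places. At a ramified place, the local condition is the inflation of $H^1(\Delta_{\gamma_v,\delta_v},H')$.

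By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} and Lemma~\ref{lem:lifts}(1), the order of this Selmer group divided by the order of its dual Selmer group equals
\[
\frac{\#H^0(G_Q,H')}{\#H^0(G_Q,\Hom(H',\overline Q^{\times}))}\cdot\frac{w_K(H')}{|H'|}\ \ge\ \frac{w_K(H')}{|H|^2}.
\]
Restriction maps the Selmer group to $\Hom_\Gamma(A_K,H')\subseteq\Hom_\Gamma(A_K,H)$, with kernel contained in $H^1(\Gamma,H')$. Take the maximum over $H'$.
\end{proof}

\section{Preparation on Hurwitz spaces}\label{sec:hurwitz}

In this section and the next, $G$ is a finite group of order prime to $q$. The subset $c\subseteq G\setminus\{1\}$ generates $G$ and is stable under conjugation and invertible powers. We divide $c$ into colors as before, and write $s_\cC$ for the number of conjugacy classes in the color $\cC$. We fix a compatible system of roots of unity in $\overline\F_q$, so that tame inertia groups have distinguished generators.

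\subsection{Local data}

A \emph{type} $\tau$ is an equivalence class of pairs $(g,y)\in c\times G$ with $ygy^{-1}=g^{q^j}$ for some $j$. The equivalence is generated by conjugation and by $(g,y)\sim(g,yg)$. The type is \emph{allowed} in the degrees $j$ for which this equation holds. Its color is that of $g$, and its \emph{mass} is $\nu(\tau)=\#\tau/|G|$.

A $G$-cover of $\PP^1_{\F_q}$ with inertia in $c$ has a type at each ramified place $v$. This type is the isomorphism class of the set of geometric points above $v$, together with the actions of $G$ and Frobenius, the map to $\PP^1$, and the inertia generators. The automorphism group of this structure is the stabilizer of $(g,y\langle g\rangle)$ modulo $\langle g\rangle$, and so has order $\nu(\tau)^{-1}$. If $C$ is a class with $C^{q^j}=C$, then the types with $g\in C$ that are allowed in degree $j$ have total mass $1$.

A \emph{datum} $x$ is a finite set of finite places, each with a type allowed in its degree. Let $\omega(x)$ be the number of places, $\deg x$ their total degree, and $\nu(x)$ the product of the masses. Let $x_\cC$ be the part of color $\cC$. The \emph{multidegree} of $x$ is $\mm=(m_\cC)$, where $m_\cC=\deg x_\cC$; note that $s_\cC\mid m_\cC$. Put $|\mm|=\sum m_\cC$. For a function $\Phi$ on data we write
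\[
\int_\mm\Phi=\sum_{x\text{ of multidegree }\mm}\nu(x)\Phi(x).
\]

Let $h(\tau,j)$ be a function of a type and a degree. We let $F_h(x)$ be the product of its values at the places of $x$. We also put $a_j^\cC(h)=\sum\nu(\tau)h(\tau,j)$, summed over the types of color $\cC$ allowed in degree $j$. Thus $a_j^\cC(1)$ equals $s_\cC$ if $s_\cC\mid j$, and $0$ otherwise.

\begin{lemma}\label{lem:mass}
\begin{enumerate}
\item If $0\le h\le4$, then the sum of $\nu(x)F_h(x)$ over the data of color $\cC$ and degree $m$ is
\[
\ll\frac{q^m}{m+1}\exp\Big(\sum_{j\le m}\frac{a_j^\cC(h)}{j}\Big).
\]
\item There is a constant $c_0>0$ such that $\int_\mm1=q^{|\mm|}\big(c_0+O(q^{-\min_\cC m_\cC/3})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a_j=a_j^\cC(h)$. There are at most $q^j/j$ finite places of degree $j$. Hence the sum in (1) is at most $q^mB_m$, where $\sum B_mu^m=\exp(\sum a_ju^j/j)$. Now
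\[
mB_m=\sum_{j\le m}a_jB_{m-j}\ll\sum_{i<m}B_i\le\exp\Big(\sum_{j\le m}a_j/j\Big).
\]

For (2), the generating function is
\[
\prod_v\Big(1+\sum_\cC a^\cC_{\deg v}(1)u_\cC^{\deg v}\Big).
\]
Compare it with the Euler products of the zeta functions $(1-(qu_\cC)^{s_\cC})^{-1}$ of the affine lines over the fields $\F_{q^{s_\cC}}$. It equals the product of these zeta functions times an Euler product in the variables $u_\cC^{s_\cC}$. The latter converges absolutely for $|u_\cC|<q^{-1/2}$ and is positive at $u_\cC=1/q$. Extracting coefficients gives (2).
\end{proof}

\subsection{Components}

By \cite[\S11]{LWZB}, there is a fine moduli scheme over $\Z[1/|G|]$ of connected tame $G$-covers of $\PP^1$ with a marked unramified point above $\infty$. It is finite \'etale over the configuration space of the branch points. Let $\cH_\mm$ be the part over $\F_q$ on which each class of color $\cC$ occurs $m_\cC/s_\cC$ times.

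The $\F_q$-points of $\cH_\mm$ are the surjections $\rho:G_Q\to G$, trivial at $\infty$ and with inertia in $c$, whose datum $x_\rho$ has multidegree $\mm$. The scheme $\cH_\mm$ covers the space $\Conf_\mm$ of configurations labelled by conjugacy classes. On this space Frobenius also permutes the labels, and $\#\Conf_\mm(\F_q)=\int_\mm1$. Let $b_G(\mm)$ be the number of geometric components of $\cH_\mm$ that are defined over $\F_q$.

For a generating union $c'$ of conjugacy classes, let $U(G,c')$ be the group with generators $[g]$ for $g\in c'$ and relations $[g][h][g]^{-1}=[ghg^{-1}]$. Let $H_2(G,c')$ be the quotient of $H_2(G,\Z)$ by the classes $g\wedge h$ of commuting pairs with $g\in c'$. The following theorem goes back to Conway--Parker, Fried--V\"olklein and Ellenberg--Venkatesh--Westerland. See \cite{Wood} and \cite[\S12]{LWZB}.

\begin{theorem}\label{thm:CP}
\begin{enumerate}
\item The kernel $\Pi(G,c')$ of $U(G,c')\to G$ is central, and
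\[
0\to H_2(G,c')\to\Pi(G,c')\to\Z^{c'/G}\to G^{\mathrm{ab}}
\]
is exact.
\item Consider tuples in $c'$ that generate $G$ and contain each class of $c'$ sufficiently often. Two of them are braid equivalent if and only if they have the same product in $U(G,c')$.
\item There is an automorphism $\varphi$ of $\Pi(G,c)$, functorial in $(G,c)$, with the following properties. It is the $q$th power on $H_2(G,c)$, it permutes $c/G$ by $q$th powers, and it sends $[g]^{|G|}$ to $[g^q]^{|G|}$. If all $m_\cC$ are sufficiently large, then $b_G(\mm)$ is the number of fixed points of $\varphi$ above the element of $\Z^{c/G}$ given by $\mm$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:components}
Let $(G,c)=(G_\xi,c_\xi)$. Assume that $c$ generates $G$ and maps onto $\bar c=\Gamma\setminus\{1\}$, and that $p\nmid q-1$. If all $m_\cC$ are sufficiently large and $\overline\mm$ is the induced multidegree for $\Gamma$, then $b_G(\mm)=b_\Gamma(\overline\mm)$.
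\end{lemma}

\begin{proof}
Let $P\subseteq\Pi(G,c)$ and $\bar P\subseteq\Pi(\Gamma,\bar c)$ be the fibers above $\mm$ and $\overline\mm$. The image of $\mm$ in $G^{\mathrm{ab}}$ is killed by $q-1$, and the kernel of $G^{\mathrm{ab}}\to\Gamma^{\mathrm{ab}}$ is a $p$-group. So $P$ is empty if and only if $\bar P$ is.

The map $H_2(G,\Z)\to H_2(\Gamma,\Z)$ is an isomorphism away from $p$. The prime-to-$p$ part of a class $\gamma\wedge\delta$ is $\gamma'\wedge\delta'$, where $\gamma',\delta'$ are the prime-to-$p$ parts of $\gamma,\delta$. The group $\langle\gamma',\delta'\rangle$ lifts isomorphically to $G$ by the Schur--Zassenhaus theorem. Hence $H_2(G,c)\to H_2(\Gamma,\bar c)$ is also an isomorphism away from $p$, and
\[
P/H_2(G,c)[p^\infty]\simeq\bar P/H_2(\Gamma,\bar c)[p^\infty].
\]
Since $q-1$ is invertible on $p$-groups, every fixed point of either quotient lifts to exactly one fixed point.
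\end{proof}

\subsection{Homology}

Let $X$ be a finite set with an action of a finite group $G'$ and an equivariant map $\ell:X\to G'$, where $G'$ acts on itself by conjugation. Then $X$ is a rack under $x\triangleright y=\ell(x)y$. The braid group acts on $X^N$ by the moves
\begin{equation}\label{eq:move}
(x,y)\longmapsto(\ell(x)y,\,x),
\end{equation}
and this defines a covering space of the configuration space of $N$ points in $\CC$.

The \emph{components} $X_1,\dots,X_s$ of a rack are the orbits of the group generated by the operators $x\triangleright-$. Let $\CHur^X_{N_1,\dots,N_s}$ be the part of the covering space given by the tuples that generate $X$ as a rack and have $N_i$ letters in $X_i$. Let $X/X_1$ be the rack of orbits of the group generated by the operators from $X_1$.

\begin{theorem}[Landesman--Levy]\label{thm:LL}
For each finite rack $X$ there are constants $A_1,A_2$ such that the following hold whenever $N_1>A_1i+A_2$, for all $N_2,\dots,N_s$.
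\begin{enumerate}
\item \cite[Theorem 1.4.1]{LL1} Adding a letter of $X_1$ induces an isomorphism from $H_i(\CHur^X_{N_1,\dots,N_s},\Q)$ to $H_i(\CHur^X_{N_1+1,N_2,\dots,N_s},\Q)$.
\item \cite[Theorem 1.4.6]{LL2} The map from any connected component of $\CHur^X_{N_1,\dots,N_s}$ to its image in $\CHur^{X/X_1}_{N_1,\dots,N_s}$ is an isomorphism on $H_i(-,\Q)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:LL}
For each finite rack $X$ there is a constant $C_X$ with the following properties.
\begin{enumerate}
\item $\dim H_i(\CHur^X_{N_1,\dots,N_s},\Q)\le C_X^{i+1}$ for all $i$ and all $N_1,\dots,N_s$.
\item Suppose that the operators from $X_1,\dots,X_r$ generate a group that is transitive on every component of $X$, and that $N_1,\dots,N_r\ge C_X(i+1)$. Then each connected component of $\CHur^X_{N_1,\dots,N_s}$ has the same $i$th Betti number as the space of configurations with $N_j$ points labelled $j$ for each $j$.
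\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:LL}(1), it suffices to prove (1) when $N=\sum N_j\ll i+1$. The space is then a cover of degree at most $|X|^N$ of a space homotopy equivalent to a complex with at most $2^N$ cells. For (2), apply Theorem~\ref{thm:LL}(2) to $X_1,\dots,X_r$ in turn. In the last quotient rack, each component is a point.
\end{proof}

We pass from homology to point counts in the standard way. Let $Y$ be a finite \'etale cover of a labelled configuration space of dimension $N$ over $\F_q$, and suppose that it lifts to the Witt vectors of $\overline\F_q$. Its Betti numbers $b_i(Y)$ are those of the corresponding complex cover, by \cite[Lemma 7.6 and Proposition 7.7]{EVW} applied after ordering the points. The trace formula and Deligne's bounds give
\begin{equation}\label{eq:trace}
\#Y(\F_q)\le q^N\sum_{i\ge0}b_i(Y)q^{-i/2},\qquad
|\#Y(\F_q)-\#Y'(\F_q)|\le q^N\sum_{i\ge i_0}b_i(Y)q^{-i/2}.
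\end{equation}
The second bound applies when $Y\to Y'$ is finite, \'etale and surjective and $b_i(Y)=b_i(Y')$ for $i<i_0$, because the cohomology of $Y'$ is then a direct summand of that of $Y$. In particular, for $q$ large in terms of $G$,
\begin{equation}\label{eq:crude}
b_G(\mm)\ll1\qquad\text{and}\qquad\#\cH_\mm(\F_q)\ll q^{|\mm|}.
\end{equation}

\subsection{Moving some of the branch points}

For each class $C\subseteq c$, fix $g_C\in C$. A \emph{mark} at a branch point of class $C$ is a point above it with inertia generator $g_C$. In terms of tuples, a marked letter is a coset $a\langle g_C\rangle$. The group $G$ acts on these cosets by left multiplication, and $\ell(a\langle g_C\rangle)=ag_Ca^{-1}$.

\begin{lemma}\label{lem:monodromy}
There is a constant $m_0$, depending only on $G$, with the following property. Let $c'\subseteq c$ be a union of classes that generates $G$. Let $Z$ be a component of the complex Hurwitz space, and let $E\sqcup S$ be the labelled branch locus of a cover in $Z$. Assume that the classes occurring in $E$ are those of $c'$, and that each occurs at least $m_0$ times. Let $D\subseteq S$ consist of points with class in $c'$.

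Then the loops of the labelled configuration $E$ in $\CC\setminus S$ act transitively on the set of covers in $Z$ with this labelled branch locus and with a mark at each point of $D$.
\end{lemma}

\begin{proof}
Take two such marked covers. We first mark all remaining points of $S$ in such a way that the two covers share an invariant.

The group $G$ acts on its central extension $U=U(G,c')$ by conjugation. For a letter $x$ whose class lies in $c'$, marked or not, put $u(x)=[\ell(x)]$. For every other class $C$, choose $u_C\in U$ above $g_C$, and let $u(a\langle g_C\rangle)$ be the conjugate of $u_C$ by $a$. The map $u$ is equivariant and lifts $\ell$. So the product of the elements $u(x)$ along a tuple is unchanged by \eqref{eq:move}.

In the first cover, mark arbitrarily the points whose class is not in $c'$. Carry these marks to the second cover along a path in $Z$. The two products now agree. Mark the other points of $S\setminus D$ arbitrarily in both covers; this does not change the products.

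Write each tuple as $(\mathbf g;x_1,\dots,x_k)$, where $\mathbf g$ comes from $E$ and the marked letters $x_i$ come from $S$. We use only moves in which no two strands of $S$ cross.

\emph{Step 1: without changing the $x_i$, we can make $\mathbf g$ generate $G$ and end in any prescribed element of $c'$.} This is the block argument of \cite[Appendix]{FV}. Let $C\subseteq c'$ be a class. Some $g\in C$ occurs more than $|g|$ times in $\mathbf g$, and we move $|g|+1$ copies to the right end of $\mathbf g$. The last $|g|$ copies form a block with product $1$, and the other letters of the full tuple still generate $G$. The block can pass any letter without either being changed. A full turn around a letter $x$ conjugates the block by $\ell(x)$ and does not change $x$. So we can replace $g$ in the block by any element of $C$. If $m_0$ is large, we can repeat this to create one block for each element of $c'$, in any order.

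\emph{Step 2: we can replace $x_i$ by $gx_i$, for any $g\in c'$, without changing the other $x_j$.} Move the last letter of $\mathbf g$ past $x_1,\dots,x_{i-1}$ by inverses of \eqref{eq:move}. This changes only that letter, by a fixed conjugation. By Step 1 we may assume that it arrives with the value $g$. Two applications of \eqref{eq:move} turn $(g,x_i)$ into a pair $(g',gx_i)$. Move $g'$ back by \eqref{eq:move}.

Since $c'$ generates $G$, Step 2 lets us make the letters $x_i$ of the two tuples equal. By Step 1 we can then make both strings $\mathbf g$ generate $G$. These strings have the same product in $U$, so they are braid equivalent by Theorem~\ref{thm:CP}(2). The resulting braid between the two original tuples becomes trivial when $E$ is forgotten, and it preserves the labels. It therefore comes from a loop of $E$ in $\CC\setminus S$.
\end{proof}

\section{Counting with local conditions}\label{sec:count}

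Throughout this section, $q$ is sufficiently large in terms of $G$. We let $\mm$ be a multidegree with $|\mm|\le n$, and $Z$ a geometric component of $\cH_\mm$ defined over $\F_q$. We let $\cB$ be a set of colors whose union $c'$ generates $G$.

\subsection{Conditions on part of the conductor}

\begin{proposition}\label{prop:linear}
Let $\alpha$ be a function on data with $|\alpha(x)|\le2^{\omega(x)}$. Assume that it is supported on data $x$ that involve only colors in $\cB$ and satisfy $m_\cC-\deg x_\cC\ge L$ for all $\cC\in\cB$. Put $\Phi(y)=\sum_{x\subseteq y}\alpha(x)$. Then
\[
\sum_{\rho\in Z(\F_q)}\Phi(x_\rho)=\int_\mm\Phi+O\big(q^{|\mm|}n^{-A}\big).
\]
\end{proposition}

\begin{proof}
There are $n^{O(1)}$ multidegrees, so we may assume that $\alpha$ is supported on a single multidegree $\kk$. For $x$ of multidegree $\kk$, put
\[
N_Z(x)=\nu(x)^{-1}\,\#\{\rho\in Z(\F_q):x\subseteq x_\rho\}.
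\]
Let $N_0(x)$ be the number of points of $\Conf_{\mm-\kk}(\F_q)$ that avoid the places of $x$. The difference to be estimated is $\sum_x\nu(x)\alpha(x)(N_Z(x)-N_0(x))$. Lemma~\ref{lem:mass} gives $\sum_x\nu(x)|\alpha(x)|^2\le n^{O(1)}q^{|\kk|}$. By the Cauchy--Schwarz inequality, it suffices to find $\varepsilon>0$ such that
\begin{equation}\label{eq:variance}
\sum_x\nu(x)\big(N_Z(x)-N_0(x)\big)^2\le n^{O(1)}q^{2|\mm|-|\kk|}2^{-\varepsilon L}.
\end{equation}

We define finite \'etale surjections $Y_2\to Y_1\to Y_0$ of varieties of dimension $2|\mm|-|\kk|$.
\begin{itemize}
\item A point of $Y_0$ is a triple $(D,B,B')\in\Conf_\kk\times\Conf_{\mm-\kk}^2$ with $D$ disjoint from $B$ and from $B'$. The sets $B$ and $B'$ may meet.
\item A point of $Y_1$ also includes a cover in $Z$ with labelled branch locus $D\sqcup B$.
\item A point of $Y_2$ also includes a cover in $Z$ with labelled branch locus $D\sqcup B'$, and a $G$-equivariant bijection over $D$ between the fibers of the two covers that preserves inertia generators.
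\end{itemize}
A datum $x$ has $\nu(x)^{-1}$ automorphisms, and the data above a given $D$ have total mass $1$. So the left side of \eqref{eq:variance} equals
\[
\#Y_2(\F_q)-2\,\#Y_1(\F_q)+\#Y_0(\F_q).
\]

Stratify $Y_0$ by $\jj=(j_{C,C'})$, where $j_{C,C'}$ is the number of points with label $C$ in $B$ and label $C'$ in $B'$. Only the strata stable under Frobenius have rational points. The stratum $Y_{0,\jj}$ is a labelled configuration space of codimension $|\jj|=\sum j_{C,C'}$. Its covers $Y_{1,\jj}$ and $Y_{2,\jj}$ lift to the Witt vectors, because $Z$ lifts and the reduced ramification divisor of the universal cover is finite \'etale over the Hurwitz scheme.

Over $\CC$, the cover $Y_{2,\jj}$ is a union of components of the covering space attached to the rack
\[
X=(c\times1)\ \sqcup\ (1\times c)\ \sqcup\ (c\times c)\ \sqcup\ \{(g,h\langle g\rangle):g\in c,\ h\in G\},
\]
with $G'=G\times G$. The four parts describe the points of $B\setminus B'$, $B'\setminus B$, $B\cap B'$ and $D$. On the first three parts, $\ell$ is the inclusion. On the last,
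\[
\ell(g,h\langle g\rangle)=(g,hgh^{-1}),\qquad
(a,b)\cdot(g,h\langle g\rangle)=\big(aga^{-1},\,bha^{-1}\langle aga^{-1}\rangle\big).
\]
The orbits of $G\times G$ on $X$ correspond to the labels in $Y_{0,\jj}$. The rack $X$ depends only on $G$ and $c$. Let $C_1$ be the largest constant that Corollary~\ref{cor:LL} gives for a subrack of $X$, and assume $q\ge4C_1^2$.

Sorting tuples by the subrack that they generate, we get $b_i(Y_{2,\jj})\le n^{O(1)}C_1^{i+1}$. The same bound follows for $Y_{1,\jj}$ and $Y_{0,\jj}$. By \eqref{eq:trace}, the strata with $|\jj|>L/(2|G|)$ therefore make an acceptable contribution to \eqref{eq:variance}.

Now let $|\jj|\le L/(2|G|)$. Let $E\subseteq B\setminus B'$ and $E'\subseteq B'\setminus B$ be the sets of points with class in $c'$. Each class of $c'$ occurs at least $L/(2|G|)$ times in each of them. A loop of $E$ does not affect the second cover, and a loop of $E'$ does not affect the first. Every bijection over $D$ is obtained by matching a set of marks on the first cover with one on the second. So Lemma~\ref{lem:monodromy} shows that $Y_{2,\jj}$ is geometrically connected once $n$ is large.

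The elements $\ell(x)$, for $x$ in a tuple of $Y_{2,\jj}$, generate a subgroup of $G\times G$ that surjects onto each factor. Its intersection with $G\times1$ is therefore normal in $G\times1$. This intersection meets every class of $c'\times1$, so it equals $G\times1$. Hence the subgroup is $G\times G$, and the tuple generates the union of the orbits that it meets.

Apply Corollary~\ref{cor:LL}(2) to this subrack and its components inside $c'\times1$ and $1\times c'$. It shows that $Y_{2,\jj}$ and $Y_{0,\jj}$ have the same Betti numbers in degrees below $\varepsilon L$, for some $\varepsilon>0$ depending on $G$. The same then holds for the intermediate cover $Y_{1,\jj}$. By \eqref{eq:trace}, the three point counts differ by $O(q^{2|\mm|-|\kk|}2^{-\varepsilon L})$. Summing over $\jj$ proves \eqref{eq:variance}.
\end{proof}

\subsection{Multiplicative weights}

Fix $\eta>0$ and a function $f$ on types with $3\eta\le f\le1$. The sequence $a_j^\cC(f)$ is periodic in $j$. Its mean $\theta_\cC$ satisfies $3\eta\le\theta_\cC\le1$. Put
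\[
J=L^{3/\eta}.
\]

\begin{proposition}\label{prop:weights}
Assume that $m_\cC\ge J^2$ for all $\cC\in\cB$. Put
\[
F(x)=\prod_{\cC\in\cB}F_f(x_\cC),\qquad\mathcal M=q^{|\mm|}\prod_{\cC\in\cB}m_\cC^{\theta_\cC-1}.
\]
Then $\int_\mm F\ll\mathcal M$, and
\[
\sum_{\rho\in Z(\F_q)}F(x_\rho)=\int_\mm F+O(\mathcal M/L).
\]
\end{proposition}

\begin{proof}
To bound the integral of a product of nonnegative functions of the $x_\cC$, we may ignore the condition that different colors use different places. So the first assertion follows from Lemma~\ref{lem:mass}(1).

\emph{Step 1: one color.} Fix $\cC\in\cB$, and consider data $x$ of color $\cC$ and degree $m=m_\cC$. Let $f'$ be the weight equal to $f$ in degrees less than $J$ and to $f-\eta$ in the other degrees. We let $(h,B,\vartheta)$ be either $(f,1,\theta_\cC)$ or $(f',J^\eta,\theta_\cC-\eta)$. By Lemma~\ref{lem:mass}(1), the integrals of $F_h$ and $F_{h-\eta}$ in degree $i$ are
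\begin{equation}\label{eq:types}
\ll Bq^i(i+1)^{\vartheta-1}\qquad\text{and}\qquad\ll Bq^i(i+1)^{\vartheta-\eta-1}.
\end{equation}

Expanding $h=(h-\eta)+\eta$ gives
\[
F_h(x)=\sum_{x=a\sqcup b}F_{h-\eta}(a)\,\eta^{\omega(b)}.
\]
Let $F_h^\sharp(x)$ be the part of this sum with $\deg b\ge J$. Then
\begin{equation}\label{eq:sharp}
F_h\le(2/\eta)F_h^\sharp,\qquad0\le F_f-F_f^\sharp\le F_{f'}.
\end{equation}
For the first inequality, note that $F_h^\sharp/F_h$ is the probability that $\deg b\ge J$ when each place is put in $b$ independently with probability $\eta/h\ge\eta$. The variable $\deg b/m$ lies in $[0,1]$ and has mean at least $\eta$. So it is at least $\eta/2$ with probability at least $\eta/2$, and $\eta m/2\ge J$ for large $n$. The second inequality holds because $\deg b<J$ forces all places of degree at least $J$ into $a$.

Next we use the identity
\[
\eta^{\omega(b)}\deg b=\eta\sum_{b=b_1\sqcup b_2}(\eta-1)^{\omega(b_1)}\deg b_2,
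\]
which follows by writing $\deg b_2$ as a sum over places. Substitute it into $F_h^\sharp$, and let $P_h$ be the sum of the terms with $\deg b_2\ge L$. Then $|F_h^\sharp-P_h|\le V_h$, where
\[
V_h(x)=\sum_{\substack{x=a\sqcup b_1\sqcup b_2\\ \deg b_2<L,\ \ m-\deg a\ge J}}F_{h-\eta}(a)\,\frac{L}{m-\deg a}.
\]

Both $P_h$ and $V_h$ have the form $\sum_{y\subseteq x}\alpha(y)$, with $|\alpha(y)|\le2^{\omega(y)}$ and with $\alpha$ supported on $m-\deg y\ge L$. For $P_h$ take $y=a\sqcup b_1$. For $V_h$ take $y=a\sqcup b_2$, and note that $\deg b_1\ge J-L\ge L$.

By \eqref{eq:types} and the inequality $1/j\le J^{-\eta}j^{\eta-1}$ for $j\ge J$, the integral of $V_h$ is
\begin{equation}\label{eq:V}
\ll Bq^m\sum_{J\le j\le m}\frac{L^2}{j}(m-j+1)^{\vartheta-\eta-1}
\ll L^2J^{-\eta}Bq^mm^{\vartheta-1}=\frac{Bq^mm^{\vartheta-1}}{L}.
\end{equation}
Here we used $\vartheta-\eta\ge\eta>0$.

\emph{Step 2: all colors.} Choose $(h_\cC,B_\cC,\vartheta_\cC)$ as above for each $\cC\in\cB$. Index the resulting functions of $x_\cC$ by $\cC$, and put $F_\cC^+=P_\cC+V_\cC$. Then $0\le F_\cC^\sharp\le F_\cC^+\le F_\cC^\sharp+2V_\cC$. As in the vector sieve \cite{BF}, it follows that
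\[
\prod_\cC F_\cC^+-2\sum_\cC V_\cC\prod_{\cC'\ne\cC}F_{\cC'}^+\ \le\ \prod_\cC F_\cC^\sharp\ \le\ \prod_\cC F_\cC^+ .
\]
The two outer functions are bounded linear combinations of functions to which Proposition~\ref{prop:linear} applies. By \eqref{eq:types} and \eqref{eq:V}, their integrals differ by $O(\mathcal M'/L)$, where
\[
\mathcal M'=q^{|\mm|}\prod_{\cC\in\cB}B_\cC m_\cC^{\vartheta_\cC-1}.
\]
Hence
\begin{equation}\label{eq:sharpcount}
\sum_{\rho\in Z(\F_q)}\prod_\cC F_\cC^\sharp(x_\rho)=\int_\mm\prod_\cC F_\cC^\sharp+O(\mathcal M'/L).
\end{equation}
By the first inequality in \eqref{eq:sharp}, both the sum and the integral of $\prod_\cC F_{h_\cC}$ are then $O(\mathcal M')$.

Finally, apply \eqref{eq:sharpcount} with all $h_\cC=f$. By the second inequality in \eqref{eq:sharp}, the difference $F-\prod_\cC F_\cC^\sharp$ is at most the sum of the products $\prod_\cC F_{h_\cC}$ in which exactly one $h_\cC$ equals $f'$. For each such product, $\mathcal M'=\mathcal M(J/m_\cC)^\eta\le\mathcal M/L$.
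\end{proof}

\section{Proof of Theorems~\ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\subsection{The ramified places of a random extension}

We first take $(G,c)=(\Gamma,\Gamma\setminus\{1\})$. For the type $\tau$ of a pair $(\gamma,\delta)$, put $\lambda_\tau=\nu(\tau)/o(\gamma)$. Let $\omega_\tau(K)$ be the number of ramified places of type $\tau$.

\begin{lemma}\label{lem:places}
Assume that $q$ is sufficiently large in terms of $\Gamma$.
\begin{enumerate}
\item The proportion of balanced fields in $\cA(n)$ tends to $1$.
\item Fix $B>0$. With $\PP_n$-probability tending to $1$, the number of ramified places of degree at most $(\log n)^B$ is $O(\log\log n)$.
\item The variables $(\omega_\tau(K)-\lambda_\tau\log n)/\sqrt{\lambda_\tau\log n}$ converge jointly to independent standard Gaussian variables.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mm$ be a balanced multidegree. By Proposition~\ref{prop:linear} and Lemma~\ref{lem:mass}(2), there are $(c_0+o(1))b_\Gamma(\mm)q^{|\mm|}$ fields of multidegree $\mm$. If there are any, then the average over them of a function $\Phi$ as in Proposition~\ref{prop:linear} is
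\begin{equation}\label{eq:average}
\int_\mm\Phi\Big/\int_\mm1\ +\ O(n^{-A}).
\end{equation}

(1) Let $r$ be the number of colors. The central elements $\prod_{\gamma\in\cC}[\gamma]^{|\Gamma|}$ are fixed by $\varphi$. So $b_\Gamma(\mm)\ge1$ when all $m_\cC$ are large and sufficiently divisible, and hence $\#\cA(n)\gg q^nn^{r-1}$. By \eqref{eq:crude}, there are $O(q^nn^{r-1}/\log n)$ unbalanced fields.

(2) Let $\alpha$ be the indicator function of the data with exactly $k$ places, all of degree at most $(\log n)^B$, where $k\ll\log\log n$. By \eqref{eq:average}, the probability of having at least $k$ such places is $O(\Lambda^k/k!+n^{-A})$, for some $\Lambda\asymp\log\log n$. Take $k=\lceil3\Lambda\rceil$.

(3) Let $\omega'_\tau$ count the places of type $\tau$ with degree in $[L,n/L]$. Let $\Lambda_\tau$ be the sum of $\nu(\tau)q^{-\deg v}$ over the places $v$ in this range at which $\tau$ is allowed. Their degrees fill one residue class modulo $o(\gamma)$, so
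\[
\Lambda_\tau=\lambda_\tau\log n+O(\log\log n).
\]
Let $x$ have a bounded number of places, all in this range. Lemma~\ref{lem:mass}(2) gives
\[
N_0(x)\Big/\int_\mm1=q^{-\deg x}\big(1+O(n^{-A})\big),
\]
since only a proportion $O(q^{-L})$ of the configurations meet $x$. By \eqref{eq:average}, every joint factorial moment of the $\omega'_\tau$ agrees, up to $O(n^{-A})$, with that of independent Poisson variables with means $\Lambda_\tau$. The method of moments proves (3) for the $\omega'_\tau$.

Each color has at most one place of degree greater than $m_\cC/2$. By \eqref{eq:average}, the expected number of the other omitted places is $O(\log\log n)$. This proves (3).
\end{proof}

\subsection{Counting lifts}

Let $(G,c)=(G_\xi,c_\xi)$ as in Section~\ref{sec:genus}. Let $\beta$ be a function on the types of $\Gamma$ such that $\beta(\gamma,\delta)\ge w_{\gamma,\delta}(H)$, and put $\beta(K)=\prod_v\beta(\gamma_v,\delta_v)$. Fix $\eta\le1/(3\max\beta)$, and define $J$ as before.

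A color $\cC$ of $G$ is \emph{big} for a multidegree $\mm$ if $m_\cC\ge J^2$. A lift of $K$ is \emph{ample} if it is surjective and the big colors of its multidegree generate $G$.

\begin{proposition}\label{prop:ample}
Assume that $q$ is sufficiently large in terms of $G$, and put
\[
S_n=\EE_n\big[\#\{\text{ample lifts of }K\}/\beta(K)\big].
\]
\begin{enumerate}
\item $S_n=O(1)$.
\item $S_n\to0$ unless every admissible pair has a lift and satisfies $\beta(\gamma,\delta)=w_{\gamma,\delta}(H)$.
\item In the remaining case, if $c$ generates $G$ and $p\nmid q-1$, then $S_n\to1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $c$ generates $G$, since otherwise there are no ample lifts. Fix a balanced multidegree $\overline\mm$ for $\Gamma$ with $b_\Gamma(\overline\mm)\ne0$. The number of fields with this multidegree is
\[
(1+o(1))\,b_\Gamma(\overline\mm)\int_{\overline\mm}1\ \asymp\ q^{|\overline\mm|}.
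\]
We estimate the sum over these fields, uniformly in $\overline\mm$.

Let $f$ be the pullback of $1/\beta$ to the types of $G$. By Lemma~\ref{lem:lifts}(1),
\begin{equation}\label{eq:localmass}
\frac1{|G|}\sum_{(g,y)\text{ lifting }(\gamma,\delta)}f(g,y)\le\frac1{|\Gamma|}.
\end{equation}
Equality holds exactly when the pair has a lift and $\beta(\gamma,\delta)=w_{\gamma,\delta}(H)$. For a color $\overline\cC$ of $\Gamma$, let $\theta(\overline\cC)$ be the sum of the $\theta_\cC$ over the colors above it. Sum \eqref{eq:localmass} over the pairs of color $\overline\cC$ allowed in degree $j$, and average over $j$. This gives $\theta(\overline\cC)\le1$. The inequality is strict for some $\overline\cC$ unless \eqref{eq:localmass} is always an equality.

Let $\mm$ be a multidegree above $\overline\mm$ whose big colors generate $G$. Since $f\le1$, Proposition~\ref{prop:weights} and \eqref{eq:crude} show that the lifts of multidegree $\mm$ contribute
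\begin{equation}\label{eq:contribution}
\ll q^{|\overline\mm|}\prod_{\cC\text{ big}}m_\cC^{\theta_\cC-1}.
\end{equation}
By Lemma~\ref{lem:mass}(1), the same expression bounds $\int_\mm F_f$ for every $\mm$.

The sum of the products in \eqref{eq:contribution} over $\mm$ factors over the colors $\overline\cC$. Write $\bar m=\bar m_{\overline\cC}\ge n/\log n$. In the factor for $\overline\cC$, the terms in which all colors are big have sum $O(\bar m^{\theta(\overline\cC)-1})$. The other terms have sum
\[
O\big(J^{O(1)}\bar m^{\theta(\overline\cC)-3\eta-1}\big)=o(1).
\]
This proves (1) and (2). It also shows that the multidegrees with a color that is not big contribute $o(q^{|\overline\mm|})$, both to the count and to $\sum_\mm\int_\mm F_f$.

In case (3), the set $c$ maps onto $\Gamma\setminus\{1\}$, because every pair $(\gamma,1)$ with $\gamma\ne1$ is admissible. Proposition~\ref{prop:weights} and Lemma~\ref{lem:components} give the total
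\[
b_\Gamma(\overline\mm)\sum_{\mm\text{ above }\overline\mm}\int_\mm F_f+o(q^{|\overline\mm|}).
\]
Since \eqref{eq:localmass} is an equality, the sum of the integrals is exactly $\int_{\overline\mm}1$.
\end{proof}

\subsection{Completion of the proofs}

Call a surjection $\phi:A_K\to H$ ample if the lifts that correspond to it in Lemma~\ref{lem:lifts}(2) are ample. These lifts differ by automorphisms of $G_\xi$, so the condition does not depend on the lift.

\begin{lemma}\label{lem:nonample}
Let $n$ be large, let $K$ be balanced, and let $\phi:A_K\to H$ be a $\Gamma$-equivariant surjection that is not ample. Then there is a proper submodule $H_1\subset H$ such that $\Gamma$ acts trivially on $H/H_1$, and such that $\phi\bmod H_1$ is the restriction of a homomorphism $G_Q\to H/H_1$. This homomorphism is trivial at $\infty$, and it ramifies only at places of degree less than $J^2$ that ramify in $K$.
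\end{lemma}

\begin{proof}
Let $\rho:G_Q\to G$ be a corresponding lift, and let $G_1\ne G$ be the normal subgroup generated by its big colors. Since $K$ is balanced, every color of $\Gamma$ lies below a big color. So $G_1$ surjects onto $\Gamma$. Put $H_1=H\cap G_1$. Then $G/G_1\simeq H/H_1$ and $[G_1,H]\subseteq H_1$. The homomorphism $\rho\bmod G_1$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2) and (3)]
Take $\eta=1/(3|H|)$. For a submodule $H'\subseteq H$, let $a_K(H')$ be the number of ample surjections $A_K\to H'$. Apply Proposition~\ref{prop:ample}(1) to each $\xi\in H^2(\Gamma,H')$, with $\beta(\gamma,\delta)=w_{\gamma,\delta}(H')\le|H|$. This gives
\begin{equation}\label{eq:amplemean}
\EE_n\big[a_K(H')/w_K(H')\big]=O(1).
\end{equation}
If $H$ has no trivial composition factor, then every surjection onto every $H'$ is ample, by Lemma~\ref{lem:nonample}. Summing \eqref{eq:amplemean} over $H'$ proves (3).

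In general, let $\omega_0$ be the number of ramified places of degree less than $J^2$. Tame inertia groups are procyclic, and $Q$ has no nontrivial unramified extension split at $\infty$. So for each $H_1$ there are at most $|H|^{\omega_0}$ homomorphisms as in Lemma~\ref{lem:nonample}. The maps $\phi$ with a given reduction modulo $H_1$ form a coset of $\Hom_\Gamma(A_K,H_1)$. A map that is not surjective has trivial reduction modulo its image. Therefore
\[
\#\Hom_\Gamma(A_K,H')\le a_K(H')+|H|^{\omega_0}\sum_{H_1\subsetneq H'}\#\Hom_\Gamma(A_K,H_1).
\]
By \eqref{eq:amplemean} and Lemma~\ref{lem:places}(2), with probability tending to $1$ we have $\omega_0\ll\log\log n$ and $a_K(H')\le g_K(H)\log n$ for all $H'$. Induction on $|H'|$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $\Hom(\Cl(K),\F_p)\simeq\Hom_\Gamma(\Cl(K),\F_p[\Gamma])$. By Theorem~\ref{thm:A}, with probability tending to $1$,
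\[
\rk_p\Cl(K)=\max_{H\subseteq\F_p[\Gamma]}\ \sum_\tau\omega_\tau(K)\log_pw_\tau(H)+O(\log\log n).
\]
Subtract $\kappa(H)\log n$ from the sum indexed by $H$, and divide by $\sqrt{\log n}$. By Lemma~\ref{lem:places}(3), the resulting variables converge jointly to the $\mathsf X(H)$. With probability tending to $1$, the maximum is not attained by any $H$ with $\kappa(H)<\kappa$. The theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

In this section we assume \eqref{eq:hyp} and $p\nmid q-1$. Undecorated $\Hom$, $\Sur$, $\Ext$ and $\otimes$ are over $\cO$. Let $N$ be a finite $\cO$-module, and let $\Delta$ be $\Gamma$ or one of the groups $\Delta_{\gamma,\delta}$. Since $T\otimes N=\Hom(T^*,N)$, the universal coefficient theorem gives a natural exact sequence
\begin{equation}\label{eq:uct}
0\to\Ext^1(H_{i-1}(\Delta,T^*),N)\to H^i(\Delta,T\otimes N)\to\Hom(H_i(\Delta,T^*),N)\to0 .
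\end{equation}

For a finitely generated $\cO$-module $X$ of free rank $u$, we have $\#\Hom(X,N)=|N|^u\,\#\Ext^1(X,N)$. The modules $H_0(\Delta_{\gamma,\delta},T^*)$ and $H_1(\Delta_{\gamma,\delta},T^*)$ have the same free rank, because rationally they are the cokernel and the kernel of $\delta-1$ on the $\gamma$-coinvariants. So Lemma~\ref{lem:lifts}(1) gives
\begin{equation}\label{eq:wTheta}
w_{\gamma,\delta}(T\otimes N)=\#\Hom(\Theta_{\gamma,\delta},N).
\end{equation}
Let $\iota(N)$ be the order of the image of $\Ext^1(H_1(\Gamma,T^*),N)\to\Ext^1(\Theta,N)$.

\begin{proposition}\label{prop:normalized}
Let $\beta$ be a function on the types of $\Gamma$ with $\beta(\gamma,\delta)\ge\#\Hom(\Theta_{\gamma,\delta},N)$. If $q$ is sufficiently large in terms of $\Gamma$, $T$ and $N$, then
\[
\lim_{n\to\infty}\EE_n\left[\frac{\#\Sur(\Cl_T(K),N)}{\beta(K)}\right]=
\begin{cases}
\dfrac{1}{\iota(N)\,|N|^d}&\text{if equality holds for all pairs},\\[2mm]
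0&\text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{proof}
Put $H=T\otimes N$. By \eqref{eq:hyp}, the $\Z_p[\Gamma]$-submodules of $H$ are the modules $T\otimes N'$ with $N'\subseteq N$. So the adjunction
\[
\Hom\big((A_K\otimes_{\Z_p}T^*)_\Gamma,N\big)=\Hom_\Gamma(A_K,H)
\]
preserves surjectivity. A map $\phi$ factors through $\Cl_T(K)$ exactly when $\phi_*\xi_K$ has trivial image in $\Hom(H_2(\Gamma,T^*),N)$. By \eqref{eq:uct}, this means that $\phi_*\xi_K$ lies in the subgroup $\Xi=\Ext^1(H_1(\Gamma,T^*),N)$.

The only composition factor of $H$ is the nontrivial module $T/\pi T$. By Lemma~\ref{lem:nonample}, all surjections are ample. Lemma~\ref{lem:lifts}(2) now gives
\[
\#\Sur(\Cl_T(K),N)=\frac1{\#Z^1(\Gamma,H)}\sum_{\xi\in\Xi}\#\{\text{ample lifts of $K$ to }G_\xi\}.
\]
We have $H_0(\Gamma,T^*)=0$. So \eqref{eq:uct} gives $H^\Gamma=0$ and $\#H^1(\Gamma,H)=\#\Xi$, whence $\#Z^1(\Gamma,H)=|N|^d\,\#\Xi$.

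By Lemma~\ref{lem:lifts}(1) and the naturality of \eqref{eq:uct}, all admissible pairs lift to $G_\xi$ if and only if $\xi$ vanishes in $\Ext^1(\Theta,N)$. There are $\#\Xi/\iota(N)$ such classes. For each of them, the normal subgroup generated by $c_\xi$ surjects onto $\Gamma$. The quotient of $G_\xi$ by this subgroup is a quotient of $H$ with trivial action, so $c_\xi$ generates $G_\xi$. The result follows from Proposition~\ref{prop:ample}.
\end{proof}

Write $\fa=\pi^a\cO$. If $a=0$, then $\Theta=0$. Part (1) of Theorem~\ref{thm:C} is then trivial, and part (2) is Proposition~\ref{prop:normalized}. So assume $a\ge1$.

Let $N=\bigoplus_{i=1}^r\cO/\pi^{k_i}$ with all $k_i\ge a$. For a finite $\cO$-module $X$, the module $\Ext^1(X,\cO/\pi^k)$ is naturally $X^\vee/\pi^kX^\vee$, where $X^\vee=\Ext^1(X,\cO)$ is the dual of $X$. Since $\fa\Theta=0$, it follows that
\begin{equation}\label{eq:large}
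\#\Hom(\Theta_{\gamma,\delta},N)=|\Theta_{\gamma,\delta}|^r,\qquad\iota(N)=\iota^r .
\end{equation}
Put
\[
W(K)=\prod_v|\Theta_{\gamma_v,\delta_v}|,\qquad
R(K)=\frac{\iota\,|\cO/\fa|^d\,|\Cl_T(K)/\fa\Cl_T(K)|}{W(K)} .
\]

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
We have
\[
|\Cl_T(K)/\fa\Cl_T(K)|^r=\sum_{N'\subseteq(\cO/\fa)^r}\#\Sur(\Cl_T(K),N').
\]
Some $\Theta_{\gamma,\delta}$ has $\cO/\fa$ as a direct summand. For this pair, $\#\Hom(\Theta_{\gamma,\delta},N')<|\Theta_{\gamma,\delta}|^r$ for every proper submodule $N'$. Apply Proposition~\ref{prop:normalized} with $\beta(\gamma,\delta)=|\Theta_{\gamma,\delta}|^r$. Together with \eqref{eq:large}, it gives $\EE_n[R^r]\to1$ for $r=1$ and $r=2$. So $R\to1$ in probability. Since $R$ is a power of $p$, we conclude that $\PP_n(R=1)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Write $M=\bigoplus_{i=1}^r\cO/\pi^{e_i}$ with all $e_i\ge1$, and put $N=\bigoplus_{i=1}^r\cO/\pi^{e_i+a}$. Then $\fa N\simeq M$. For every finite $\cO$-module $X$,
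\begin{equation}\label{eq:closure}
\#\Sur(X,N)=|X/\fa X|^r\,\#\Sur(\fa X,M).
\end{equation}
This identity is due to Liu \cite[Proposition 9.3]{Liu}, and we recall why it holds. The restriction map $\Hom(X,N)\to\Hom(\fa X,\fa N)$ has kernel $\Hom(X/\fa X,N)$, of order $|X/\fa X|^r$. It is surjective, as one sees by counting when $X$ and $N$ are cyclic. A homomorphism is surjective if and only if its restriction is, because $\pi^a$ induces an isomorphism $N/\pi N\to\fa N/\pi\fa N$.

Let $S(K)=\#\Sur(\fa\Cl_T(K),M)$. By \eqref{eq:closure}, \eqref{eq:large} and Proposition~\ref{prop:normalized},
\[
\EE_n[SR^r]=\iota^r|\cO/\fa|^{dr}\,\EE_n\left[\frac{\#\Sur(\Cl_T(K),N)}{W(K)^r}\right]\longrightarrow\frac{|\cO/\fa|^{dr}}{|N|^d}=|M|^{-d}.
\]

It remains to remove the factor $R^r$. We have $(SR^r)^2\ll\#\Hom(\Cl_T(K),N\oplus N)/W(K)^{2r}$. The right side has bounded mean, by Proposition~\ref{prop:normalized} applied to the submodules of $N\oplus N$. By part (1) and the Cauchy--Schwarz inequality,
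\[
\EE_n\big[SR^r\,\mathbf 1_{R\ne1}\big]\longrightarrow0 .
\]
Theorem~\ref{thm:A}(1) for the module $T/\fa T$ shows, by \eqref{eq:wTheta}, that $R$ is bounded below by a positive constant. Hence also $\EE_n[S\,\mathbf 1_{R\ne1}]\to0$, and $\EE_n[S]\to|M|^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(3)]
Consider a sequence of random finite $\cO$-modules whose expected numbers of surjections onto $N$ tend to $|N|^{-d}$ for every finite $N$. By \cite[\S6]{WW} (see also \cite{SW}), the probability of each isomorphism class $M$ then tends to the value stated in (3).

Suppose that (3) fails. Then there are $\varepsilon>0$ and $q_i\to\infty$ such that, for each $i$, the probability in question differs from that value by at least $\varepsilon$ for infinitely many $n$. Enumerate the finite $\cO$-modules. Choose one such $n=n_i$, so large that the $N$-moment is within $1/i$ of $|N|^{-d}$ for each of the first $i$ modules $N$ to which part (2) applies over $\F_{q_i}$. The resulting sequence contradicts the previous paragraph.
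\end{proof}

\section{A conjecture for number fields}\label{sec:conj}

The constants in our theorems come from local counts, which also make sense over $\Q$. There, call $(\gamma,\delta)$ admissible whenever $\gamma\ne1$ and $\delta$ normalizes $\langle\gamma\rangle$, and let $o(\gamma)$ be the number of generators of $\langle\gamma\rangle$. Define $\kappa$, $\mathsf X(H)$ and $\fa$ by the same formulas as before. To avoid the effects of roots of unity and of wild ramification, we state only the following case.

\begin{conjecture}
Let $p$ be odd. Let $K$ be uniformly distributed among the totally real $\Gamma$-extensions of $\Q$ that are unramified at the primes dividing $p|\Gamma|$ and whose product of ramified primes is at most $X$. Let $X\to\infty$.
\begin{enumerate}
\item The variable $(\rk_p\Cl(K)-\kappa\log\log X)/\sqrt{\log\log X}$ has the limit law of Theorem~\ref{thm:B}.
\item If $T$ satisfies \eqref{eq:hyp}, then $\fa\Cl_T(K)$ has the limit law of Theorem~\ref{thm:C}(3).
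\end{enumerate}
\end{conjecture}

\begin{thebibliography}{LWZB24}

\bibitem[BF94]{BF} J. Br\"udern and \'E. Fouvry, \emph{Lagrange's four squares theorem with almost prime variables}, J. Reine Angew. Math. \textbf{454} (1994), 59--96.

\bibitem[CL84]{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Number Theory, Noordwijkerhout 1983, Lecture Notes in Math. 1068, Springer, 1984, 33--62.

\bibitem[CM90]{CM} H. Cohen and J. Martinet, \emph{\'Etude heuristique des groupes de classes des corps de nombres}, J. Reine Angew. Math. \textbf{404} (1990), 39--76.

\bibitem[ES26]{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, preprint, arXiv:2601.01242.

\bibitem[EVW16]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. (2) \textbf{183} (2016), 729--786.

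\bibitem[FV91]{FV} M. D. Fried and H. V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. \textbf{290} (1991), 771--800.

\bibitem[Ger87]{Gerth} F. Gerth III, \emph{Extension of conjectures of Cohen and Lenstra}, Exposition. Math. \textbf{5} (1987), 181--184.

\bibitem[KL25]{KL} P. Koymans and Y. Liu, \emph{Statistics of bad parts of class groups}, preprint, arXiv:2512.22849.

\bibitem[KP22]{KP} P. Koymans and C. Pagano, \emph{On the distribution of $\Cl(K)[l^\infty]$ for degree $l$ cyclic fields}, J. Eur. Math. Soc. \textbf{24} (2022), 1189--1283.

\bibitem[KS26]{KS} P. Koymans and A. Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, preprint, arXiv:2606.31649.

\bibitem[LL25a]{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, preprint, arXiv:2503.03861.

\bibitem[LL25b]{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and asymptotic moments of Selmer groups}, preprint, arXiv:2510.02068.

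\bibitem[Liu24]{Liu} Y. Liu, \emph{On the distribution of class groups of abelian extensions}, with an appendix by P. Koymans, preprint, arXiv:2411.19318.

\bibitem[LWZB24]{LWZB} Y. Liu, M. M. Wood and D. Zureick-Brown, \emph{A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math. \textbf{237} (2024), 49--116.

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[SW22]{SW} W. Sawin and M. M. Wood, \emph{The moment problem for random objects in a category}, preprint, arXiv:2210.06279.

\bibitem[Shu24]{Sh} M. Shusterman, \emph{The tamely ramified geometric quantitative minimal ramification problem}, Compos. Math. \textbf{160} (2024), 21--51.

\bibitem[Smi22]{Smith} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

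\bibitem[Wan22]{Wang} W. Wang, \emph{Distribution of the bad part of class groups}, preprint, arXiv:2211.10111.

\bibitem[WW21]{WW} W. Wang and M. M. Wood, \emph{Moments and interpretations of the Cohen--Lenstra--Martinet heuristics}, Comment. Math. Helv. \textbf{96} (2021), 339--387.

\bibitem[Woo21]{Wood} M. M. Wood, \emph{An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland}, Res. Math. Sci. \textbf{8} (2021), Paper No. 21.

\end{thebibliography}
\end{document}
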